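\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\me}{\mathrm e}
\newcommand{\md}{\mathrm d}
\newcommand{\ve}{\mathbf e}
\newcommand{\ent}{\mathsf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
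\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Missing tilts for non-convex gradient models]{Phase separation and missing tilts for the Ginzburg--Landau interface model with non-convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $\nabla\phi$ interface model on $\Z^d$, $d\ge2$, with an even potential that has a single global minimum. For a generic non-convex potential of this kind we prove that, at low temperature, there is a segment of tilts for which no tempered ergodic gradient Gibbs measure exists. On this segment the surface tension is affine, and under tilted periodic boundary conditions the variance of height differences grows quadratically in the distance. The same holds for the Biskup--Koteck\'y mixture of two Gaussians, for any ratio of the two conductances, if the softer one has small weight. The main tool is a substitute for the chessboard estimate in the direction of the tilt, where reflection positivity fails.
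\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and let $\ve_1,\dots,\ve_d$ be the unit vectors of $\Z^d$. An \emph{interface} is a function $\phi\colon\Z^d\to\R$, considered up to an additive constant. For an edge $e=\{x,x+\ve_i\}$ we put $\nabla\phi(e):=\phi(x+\ve_i)-\phi(x)$. A \emph{potential} is an even continuous function $V\colon\R\to\R$ such that, for some $m\ge2$ and $c,C>0$,
\begin{align}\label{eq:growth}
 c|t|^m-C\;\le\;V(t)\;\le\;C(1+|t|^m),\qquad t\in\R.
\end{align}
A law $\mu$ on interfaces is a \emph{gradient Gibbs measure} if for every finite $\La\subset\Z^d$, given the height differences outside $\La$, the heights in $\La$ have a density proportional to $\exp(-\sum_{e\cap\La\ne\emptyset}V(\nabla\phi(e)))$. We write $\mu[\,\cdot\,]$ for expectations. A translation invariant law $\mu$ is \emph{tempered} if $\mu[|\nabla\phi(e)|^m]<\infty$ for all $e$, and its \emph{tilt} is then the vector with entries $\mu[\phi(\ve_i)-\phi(0)]$.

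A tilt $u\in\R^d$ is imposed in finite volume as follows. Let $\La_L:=\{1,\dots,L\}^d$. On the set of $\phi$ such that $\phi(0)=0$ and $\phi(x)-u\cdot x$ is $L\Z^d$-periodic, let $\mu_{L,u}$ be the probability measure with Lebesgue density
\begin{align*}
 \frac1{Z_{L,u}}\exp\Big(-\sum_{x\in\La_L}\sum_{i=1}^dV\big(\phi(x+\ve_i)-\phi(x)\big)\Big).
\end{align*}
The \emph{surface tension} is the convex function $\si(u):=-\lim_{L\to\infty}L^{-d}\ln Z_{L,u}$, see Lemma~\ref{lem:vp} below.

Suppose first that $0<c_-\le V''\le c_+$. Funaki and Spohn \cite{FS97} proved that every $u$ is the tilt of exactly one tempered ergodic gradient Gibbs measure. The surface tension is strictly convex \cite{DGI00,GOS01}, and the fluctuations are those of a Gaussian free field \cite{NS97,GOS01}. In $d=2$, Andres, Deuschel and Slowik \cite{ADS20} deduced from their asymptotics for the potential kernel of the random conductance model that, for every tilt, $\var[\phi(x)-\phi(0)]$ is asymptotic to a multiple of $\ln|x|$. They close by observing that the lower bound on $V''$ is the harder one to remove, because the construction of the Gibbs measure depends on it.

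Sheffield \cite{Sh05} extended existence, uniqueness and strict convexity to convex potentials. For non-convex potentials, strict convexity of $\si$ is known in high temperature regimes \cite{CDM09,CD12}, and at low temperature for small tilts \cite{AKM16,ABKM19}. Biskup and Koteck\'y \cite{BK07} showed that uniqueness can fail at zero tilt, see also \cite{Bu21}. Nevertheless, every tempered ergodic gradient Gibbs measure with zero tilt scales to a Gaussian free field for mixtures of Gaussians \cite{BS11}. Buchholz, Cotar and Schweiger \cite{BCS26} recently proved this for all $V$ with bounded $V''$ and $V'(t)\ge ct$ on $[0,\infty)$. They state as an open problem whether, for non-convex $V$, an ergodic gradient Gibbs measure with a prescribed non-zero tilt exists at all.

We show that the answer is negative, and that at low temperature this is the generic situation.

\begin{assumption}\label{ass:V}
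The potential $V$ is of class $C^2$ and has the following properties.
\begin{enumerate}[(i)]
\item The only global minimiser of $V$ is $0$, and $V''(0)>0$.
\item Some affine function lies below $V$ and touches it at exactly two points $a<b$.
\item $V''(a)>0$, $V''(b)>0$ and $V''(a)\ne V''(b)$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:main}
Let $d\ge2$ and suppose that Assumption~\ref{ass:V} holds. Let $\de\in(0,1/2)$ and $I:=[a+\de(b-a),\,b-\de(b-a)]$. Then, for all sufficiently large $\be$, the model with potential $\be V$ has the following properties.
\begin{enumerate}[(i)]
\item For $u\in I$ there is no tempered ergodic gradient Gibbs measure with tilt $u\ve_1$.
\item The function $u\mapsto\si(u\ve_1)$ is affine on $I$.
\item For all $u\in I$ and $n\ge1$,
\begin{align*}
 \liminf_{L\to\infty}\,\var_{\mu_{L,u\ve_1}}\big[\phi(n\ve_1)-\phi(0)\big]\;\ge\;\tfrac14\,\de^2(b-a)^2\,n^2.
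\end{align*}
\end{enumerate}
\end{theorem}

Our second result concerns the model of \cite{BK07}, in which $\phi$ is a Gaussian free field among random conductances taking two values.

\begin{theorem}\label{thm:BK}
Let $d\ge2$, $\ka>\ka'>0$ and $\de\in(0,1/2)$. For $p\in(1/2,1)$ let
\begin{align*}
 V(t):=-\ln\big(p\,\me^{-\ka t^2/2}+(1-p)\,\me^{-\ka't^2/2}\big),\qquad
 s:=\Big(\frac{2\ka\ka'}{\ka-\ka'}\,\ln\frac p{1-p}\Big)^{1/2}.
\end{align*}
If $p$ is sufficiently close to $1$, then the model with potential $V$ has properties \textup{(i)--(iii)} of Theorem~\ref{thm:main} with $a=s/\ka$ and $b=s/\ka'$.
\end{theorem}

\begin{remark}\label{rem:main}
(i) \emph{Genericity.} Let $V$ be any non-convex $C^2$ potential satisfying Assumption~\ref{ass:V}-(i). Its convex envelope has an affine piece, so some supporting line touches $V$ on a compact subset of $(0,\infty)$ containing two points $a<b$. Add an even non-negative function, compactly supported away from $0$, which vanishes at $a$ and $b$ and nowhere else on this set. It can be chosen arbitrarily small in $C^2$ and such that the sum satisfies all of Assumption~\ref{ass:V}.

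(ii) \emph{Earlier examples.} The potentials of Theorem~\ref{thm:BK} belong to the classes treated in \cite{BS11,BCS26}. The transition at zero tilt in \cite{BK07} is proved for large $\ka/\ka'$, whereas here the ratio is arbitrary. Missing slopes are known for the ferroelectric six-vertex model, which is exactly solvable and has a plaquette interaction \cite{Ag22}. We are not aware of an earlier published proof of (i) or (ii) in Theorem~\ref{thm:main} for any real-valued nearest neighbour model with a continuous potential.

(iii) \emph{Mechanism.} At zero temperature a tilt $u\ve_1$ with $a<u<b$ is realised by stacking layers of slopes $a$ and $b$ in any order. So energy alone does not decide whether the two slopes mix. The layers separate because the Gaussian fluctuations about them attach a free energy of order one per unit area to each change of slope. This is where $V''(a)\ne V''(b)$ enters.

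(iv) \emph{Limitations.} We use reflection positivity in the directions orthogonal to the tilt, so we only treat tilts along a coordinate axis. We expect an open set of missing tilts but do not prove it. The symmetric double well $(t^2-1)^2$ is not covered.
\end{remark}

The outline of the proof is that of the chessboard approach to first-order transitions \cite{FILS78,KS82,Bi09}. Chessboard estimates were combined with a Gaussian free energy computation in \cite{BCK04}, and transferred to infinite-volume Gibbs measures in \cite{BK06}. Reflection positivity in only some directions was used for interfaces in \cite{SV07,AGP26}.

The new difficulty is that a tilt destroys reflection positivity in direction $\ve_1$, which is the direction in which order has to be proved. The transfer operator $T$ in this direction is not self-adjoint, and a priori $\|T^n\|$ may far exceed the $n$-th power of its spectral radius. Theorem~\ref{thm:power} shows that the ratio is at most $\me^{\ep N}$, where $N$ is the area of the cross-section, \emph{uniformly in $n$}. To prove it we take an $n$ at which the ratio sets a record. This forces both ends of the slab to be close to one of the two Gaussian phases. The remaining reflections then allow us to flatten the ends at small cost, and flat ends can be glued together.

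Section~\ref{sec:free} collects the thermodynamic facts we need. Section~\ref{sec:transfer} is devoted to the transfer operator, and Section~\ref{sec:sep} completes the proofs. The letters $c$ and $C$ stand for positive constants whose values may vary from line to line.

\section{Free energy and surface tension}\label{sec:free}

The arguments in this section are standard, cf.\ \cite{Sh05,KL14}. We include them since we need them without convexity. The potential $V$ is fixed, and constants may depend on it.

\subsection{Specific free energy}
Given a \emph{stress} $s\in\R^d$, attach the potential $W_e(t):=V(t)-s_it$ to the edges $e$ parallel to $\ve_i$. For a finite connected subgraph $\La$ of $\Z^d$ or of a discrete cylinder, let $H_\La:=\sum_{e\subset\La}W_e(\nabla\phi(e))$. We equip $\R^\La/\R$ with the Lebesgue measure obtained by pinning any one height. Let $Z_\La:=\int\me^{-H_\La}$, and let $\gamma_\La$ have density $\me^{-H_\La}/Z_\La$. The free energy in $\La$ of a law $\nu$ is
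\begin{align}\label{eq:F}
 F_\nu(\La)\;:=\;\Ent(\nu|_\La\,|\,\gamma_\La)-\ln Z_\La\;=\;\nu[H_\La]-\ent_\nu(\La).
\end{align}
Here $\Ent$ is relative entropy and $\ent_\nu(\La)$ is the differential entropy of $\nu|_\La$. The second formula applies when $\nu[H_\La]<\infty$, and otherwise $F_\nu(\La)=\infty$. The map $\nu\mapsto F_\nu(\La)$ is convex, has weakly compact level sets, and is affine up to an error $\ln2$. Adding constants to the $W_e$ merely shifts it by a constant.

\begin{lemma}\label{lem:sfe}
The limits $P(s):=\lim_nn^{-d}\ln Z_{\La_n}$ and, for translation invariant $\mu$, $f_s(\mu):=\lim_nn^{-d}F_\mu(\La_n)$ exist. We have $\min f_s=-P(s)$, and the minimum is attained at a tempered ergodic measure. If $F_{\nu_n}(\La_n)\le-P(s)n^d+o(n^d)$, then the averages of the $\nu_n$ over translations are tight and their limit points minimise $f_s$.
\end{lemma}

\begin{proof}
Add constants so that $W_e\ge0$ and $\int\me^{-W_e}\le1$. Then single edges have non-negative free energy. If $\La$ is partitioned into connected pieces, choose edges joining the pieces into a tree. Subadditivity of entropy shows that $F_\nu(\La)$ is at least the sum of the free energies of the pieces. Partition $\La_n$ into translates of $\La_k$ and single vertices, and sum over the $k^d$ positions of the grid. This gives
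\begin{align*}
 \sum_{x:\,x+\La_k\subset\La_n}F_\nu(x+\La_k)\;\le\;k^d\,F_\nu(\La_n).
\end{align*}
Hence $f_s(\mu)$ exists and equals $\sup_kk^{-d}F_\mu(\La_k)$. So $f_s$ is affine and has compact level sets. By the same inequality and convexity, if $n^{-d}F_{\nu_n}(\La_n)\le A+o(1)$ along a sequence, then the translation averages are tight and their limit points satisfy $f_s\le A$. Apply this to $\nu_n=\gamma_{\La_n}$. Since also $F_\mu(\La_n)\ge-\ln Z_{\La_n}$ for every $\mu$, the limit $P(s)$ exists and equals $-\min f_s$. Finally, an extreme point of the set of minimisers is ergodic, and it is tempered by \eqref{eq:growth}.
\end{proof}

For even $L$ let $\T:=(\Z/L\Z)^{d-1}$ and $\cC_L:=\{0,\dots,L\}\times\T$.

\begin{lemma}\label{lem:fold}
Let $s$ be parallel to $\ve_1$ and let $\mu$ minimise $f_s$. There are laws $\nu_L$ on $\R^{\cC_L}/\R$ which agree with $\mu$ on $K_L:=\{0,\dots,L\}\times\{0,\dots,L/2\}^{d-1}$ and satisfy $F_{\nu_L}(\cC_L)\le-P(s)L^d+o(L^d)$.
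\end{lemma}

\begin{proof}
Tiling a large cube by translates of $K_L$ gives $F_\mu(K_L)\le-P(s)|K_L|+o(L^d)$. Start from $\mu|_{K_L}$. For $i=2,\dots,d$ in turn, take two copies of the current field which agree on the set $\{x_i\in\{0,L/2\}\}$ and are conditionally independent given the height differences on this set. Reflect one copy in the $i$-th coordinate and join the two. As $W_e$ is even for $e$ parallel to $\ve_i$, the energy is doubled, up to $O(L^{d-1})$. The new entropy is twice the old one minus the entropy of the field on the common set. The latter is at most $CL^{d-1}\ln L$, because all height differences have first moment $O(L)$.
\end{proof}

\subsection{The variational principle}

Let $\mu$ be tempered and ergodic with tilt $u$. By the ergodic theorem, $(\phi(n\ve_i)-\phi(0))/n$ converges in $L^m$. The limit is invariant under all translations, since increments along neighbouring parallel lines differ by two gradients. So it equals $u_i$, and
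\begin{align}\label{eq:sublin}
 \|\phi(x)-\phi(0)-u\cdot x\|_{L^m(\mu)}=o(|x|),\qquad|x|\to\infty.
\end{align}
Note also that $f_s(\mu)=f_0(\mu)-s\cdot u$.

\begin{lemma}\label{lem:vp}
\begin{enumerate}[(i)]
\item The limit $\si$ exists and is convex, and $P(s)=\sup_u(s\cdot u-\si(u))$.
\item If $\mu$ is tempered and ergodic with tilt $u$, then $f_0(\mu)\ge\si(u)$. Equality holds if $\mu$ is a gradient Gibbs measure.
\item If $s$ is a subgradient of $\si$ at $u$, then $(\mu_{L,u})_L$ is tight and its limit points minimise $f_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} In the first two steps $s=0$. Let $\tilde Z_n(u)$ be the integral of $\me^{-H_{\La_n}}$ over all $\phi\in\R^{\La_n}$ with $|\phi(x)-u\cdot x|\le1/2$ on the inner boundary of $\La_n$. Let $g$ be a Lipschitz function equal to $u\cdot x$ on this boundary, and affine with gradients $u^j$ on some disjoint cubes of side $k$ in $\La_n$. Impose $|\phi-g|\le1/2$ outside the interiors of these cubes. This yields
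\begin{align*}
 \ln\tilde Z_n(u)\;\ge\;\sum_j\ln\tilde Z_k(u^j)-C\,\#\{e\subset\La_n:\ e\text{ lies in none of the cubes}\},
\end{align*}
where $C$ depends on the Lipschitz constant. Taking $g$ affine shows that $\tilde\si(u):=-\lim_nn^{-d}\ln\tilde Z_n(u)$ exists, and it is finite by \eqref{eq:growth}. If $u$ is a convex combination of $u'$ and $u''$, take $g(x)-u\cdot x$ to be a sawtooth of period $\sqrt n$ such that $\nabla g\in\{u',u''\}$, cut off within distance $\sqrt n$ of the boundary. Letting $n\to\infty$ and then $k\to\infty$ shows that $\tilde\si$ is convex.

\emph{Step 2.} We prove (ii) with $\tilde\si$ in place of $\si$. Let $\phi$ have law $\mu$, normalised so that $\tilde\phi(x):=\phi(x)-u\cdot x$ vanishes at a vertex $x_0\notin\La_n$ adjacent to $\La_n$. Let $\La'\subset\La_n$ be the concentric cube of side $n':=n-2\lfloor\ep n\rfloor$. Let $\vartheta\colon\Z^d\to[0,1]$ be $C/(\ep n)$-Lipschitz, equal to $1$ on $\La'$ and to $0$ outside the interior of $\La_n$. Let $\xi$ and $(\xi_x)$ be independent and uniform on $[-1/2,1/2]$.

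Consider first the field equal to $\phi+\xi$ on $\La'$ and to $u\cdot x+\vartheta\tilde\phi+\xi_x$ on $\La_n\setminus\La'$. It satisfies the boundary condition of Step~1, and its entropy is at least $\ent_\mu(\La')$. By \eqref{eq:growth} and \eqref{eq:sublin}, the edges not contained in $\La'$ have total expected energy at most $C\ep n^d+o(n^d)$. Hence
\begin{align*}
 -\ln\tilde Z_n(u)\le F_\mu(\La')+C\ep n^d+o(n^d),
\end{align*}
and $\tilde\si(u)\le f_0(\mu)$ follows.

Now let $\mu$ be Gibbs. Given the field outside $\La_n$, its conditional law minimises the energy of the edges meeting $\La_n$ minus the entropy. Compare it with the following field. On $\La'$ it is an independent sample of the measure with partition function $\tilde Z_{n'}(u)$, and on $\La_n\setminus\La'$ it equals $u\cdot x+(1-\vartheta)\tilde\phi+\xi_x$. Its entropy given all of $\phi$ is that of the sample, and the energy outside $\La'$ is bounded as before. Under $\mu$, the conditional entropy of the heights in $\La_n$ is at most $\ent_\mu(\La_n\cup\{x_0\})\le\ent_\mu(\La_n)+C$. Therefore
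\begin{align*}
 F_\mu(\La_n)\le-\ln\tilde Z_{n'}(u)+C\ep n^d+o(n^d),
\end{align*}
which gives $f_0(\mu)\le\tilde\si(u)$.

\emph{Step 3.} Let $s$ be arbitrary. Under $\mu_{L,u}$ the stress terms add up to $s\cdot u\,L^d$. The potentials $W_e$ of the edges that wrap around the torus are bounded below. Thus
\begin{align*}
 \me^{-CL^{d-1}}\tilde Z_L(u)\;\le\;Z_{L,u}\;\le\;\me^{CL^{d-1}-s\cdot uL^d}Z_{\La_L}.
\end{align*}
In particular $P(s)\ge\sup_u(s\cdot u-\tilde\si(u))$. The reverse inequality follows from Step~2, applied to an ergodic minimiser of $f_s$. Choosing for $s$ a subgradient of $\tilde\si$ at $u$, we see from the display that $\si(u)$ exists and equals $\tilde\si(u)$. This proves (i) and (ii). For such $s$,
\begin{align*}
 F_{\mu_{L,u}}(\La_L)\le-\ln Z_{L,u}-s\cdot u\,L^d+CL^{d-1}=-P(s)L^d+o(L^d),
\end{align*}
so (iii) follows from Lemma~\ref{lem:sfe}.
\end{proof}

\section{The transfer operator in the direction of the tilt}\label{sec:transfer}

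\subsection{Setting and results}
We measure heights in units of the thermal fluctuations. Both theorems then fit into the following framework.

\begin{assumption}\label{ass:family}
For $\be\ge1$ we are given a potential $V_\be$, a function $U_\be(t)=V_\be(t)-s_\be t-r_\be$, and points $a=a_\be<b=b_\be$ with $b-a\to\infty$ as $\be\to\infty$. There are positive constants $\ka_0,\ka_a,\ka_b,c,C$ and $m\ge2$, independent of $\be$, such that $\ka_a\ne\ka_b$ and the following hold for $\al\in\{a,b\}$.
\begin{enumerate}[(i)]
\item $V_\be(t)\to\ka_0t^2/2$ and $U_\be(\al+t)\to\ka_\al t^2/2$ locally uniformly as $\be\to\infty$.
\item $V_\be(t)\ge ct^2-C$ and $U_\be(t)\ge c\dist(t,\{a,b\})^2-C$.
\item $V_\be(t)\le C(1+|t|^m)$ and $U_\be(\al+t)\le C(1+|t|^m)$.
\end{enumerate}
\end{assumption}

This assumption is in force from now on. Fix $h_0<\infty$ and let $|h|\le h_0$. Edges parallel to $\ve_1$ are called \emph{longitudinal} and carry the potential
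\begin{align*}
 W_e(t)\;=\;U(t)\;:=\;U_\be(t)-h\,\frac{t-a}{b-a}.
\end{align*}
All other edges carry $W_e=V_\be$. Up to additive constants this is the setting of Section~\ref{sec:free} with stress $(s_\be+h/(b-a))\ve_1$. We write $P_\be(h):=\lim_nn^{-d}\ln Z_{\La_n}$ for these edge potentials. A \emph{minimiser} is a minimiser of the corresponding specific free energy.

\begin{theorem}\label{thm:order}
\begin{enumerate}[(i)]
\item There are $p_a,p_b\in\R$, independent of $h_0$, such that $P_\be(h)\to\max\{p_a,p_b+h\}$ as $\be\to\infty$.
\item Let $\de>0$ and let $\be$ be large enough. For every $|h|\le h_0$ and every minimiser $\mu$ there is a random variable $\al_\infty\in\{a,b\}$ such that
\begin{align*}
 \mu\big[|\nabla\phi(e)-\al_\infty|\big]\le\de(b-a)\qquad\text{for all longitudinal }e.
\end{align*}
\end{enumerate}
\end{theorem}

Let $L$ be a power of two and $N:=|\T|=L^{d-1}$. For $\eta\in X:=\R^\T/\R$, represented with $\eta(0)=0$, put $v_0(\eta):=\exp(-\frac12\sum_{e\subset\T}V_\be(\nabla\eta(e)))$. The \emph{transfer operator} $T$ on $L^2(X)$ has the kernel
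\begin{align}\label{eq:T}
 T(\eta,\eta')\;:=\;v_0(\eta)\,v_0(\eta')\int_\R\exp\Big(-\sum_{y\in\T}U\big(\eta'(y)+z-\eta(y)\big)\Big)\,\md z.
\end{align}
The partition function of $\{0,\dots,n\}\times\T$ is $\langle v_0,T^nv_0\rangle$. From here on, constants do not depend on $\be$, $h$, $L$, $n$, or on the parameters $R,M,\ell$ introduced below.

The \emph{deviation} $D(e)$ of an edge is $\dist(\nabla\phi(e),\{a,b\})$ if $e$ is longitudinal, and $|\nabla\phi(e)|$ otherwise. The \emph{type} of a longitudinal edge is the point of $\{a,b\}$ closest to $\nabla\phi(e)$, say $a$ in case of a tie. For large $\be$, Assumption~\ref{ass:family}-(ii) gives
\begin{align}\label{eq:coercive}
 W_e(\nabla\phi(e))\ge cD(e)^2-C.
\end{align}
Integrating along a spanning tree, we obtain
\begin{align}\label{eq:crude}
 \|v_0\|\le C^N,\qquad T(\eta,\eta')\le C^Nv_0(\eta)v_0(\eta').
\end{align}
So $T$ is a Hilbert--Schmidt operator with a positive kernel, and $\|T\|\le C^N$. Let $\rho:=\lim_n\|T^n\|^{1/n}$ be its spectral radius. The kernel is not symmetric in general, but
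\begin{align}\label{eq:sym}
 T^n(\eta,\eta')=T^n(-\eta',-\eta).
\end{align}

We write $A\lesssim B$ if, for every $\ep>0$, we have $A\le\me^{\ep N}B$ once $\be$ and $L$ are large enough. The thresholds may depend on $\ep,R,M,\ell$, but not on $h$, $n$ or the configuration.

\begin{theorem}\label{thm:power}
We have $\sup_{n\ge0}\rho^{-n}\|T^n\|\lesssim1$.
\end{theorem}

The rest of this section proves Theorem~\ref{thm:power}. Theorem~\ref{thm:order} is deduced from it in Section~\ref{sec:sep}.

\subsection{The Gaussian operators}
For $\al\in\{a,b\}$ define $G_\al$ by \eqref{eq:T}, with $V_\be(t)$ replaced by $\ka_0t^2/2$ and $U(t)$ by $\ka_\al(t-\al)^2/2-h\one_{\{\al=b\}}$. The shift by $\al$ is absorbed in $z$, so $G_\al$ is self-adjoint and independent of $\be$. Let $\la_\al$ be its norm, $\psi_\al>0$ the normalised top eigenfunction, and $\la:=\max\{\la_a,\la_b\}$. Let $\chi_M$ be the indicator of $X_M:=\{\eta\in X:\max\eta-\min\eta\le M\}$. Both $\psi_\al$ and $\chi_M$ are even.

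\begin{lemma}\label{lem:gauss}
\begin{enumerate}[(i)]
\item There are $p_a,p_b$ with $N^{-1}\ln\la_\al\to p_\al+h\one_{\{\al=b\}}$ as $L\to\infty$. Moreover, $\|\chi_1\psi_\al\|\ge c^N$.
\item For $\ell\ge1$ and $\eta,\eta'\in X_M$,
\begin{align*}
 \bigg|\ln\frac{G_\al^\ell(\eta,\eta')}{\la_\al^\ell\,\psi_\al(\eta)\psi_\al(\eta')}\bigg|\;\le\;CN\Big(\frac{M^2}\ell+\frac1{\sqrt\ell}\Big).
\end{align*}
\item There is $\tau>0$ such that $\|G_aG_b\|=\|G_bG_a\|\le\me^{-3\tau N}\la_a\la_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ka=\ka_\al$. Expand $\eta$ in a real orthonormal eigenbasis of the Laplacian on $\T$, indexed by the momenta $k\in(-\pi,\pi]^{d-1}$. The constant mode contributes the scalar $\sqrt{2\pi/\ka}$. Up to this factor and $\exp(hN\one_{\{\al=b\}})$, the operator $G_\al$ is the tensor product over $k\ne0$ of the operators $G_{\al,k}$ on $L^2(\R)$ with kernels
\begin{align*}
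 \exp\Big(-\frac\omega4x^2-\frac\ka2(x-x')^2-\frac\omega4x'^2\Big),\qquad\omega:=\ka_0\sum_i(2-2\cos k_i).
\end{align*}
Define $\theta>0$ by $\cosh\theta=1+\omega/(2\ka)$, so that $c|k|\le\theta\le C$. The top eigenvalue of $G_{\al,k}$ is simple and equals $\la_{\al,k}=\sqrt{2\pi/\ka}\,\me^{-\theta/2}$. Its eigenfunction is
\begin{align}\label{eq:ground}
 \psi_{\al,k}(x)=(w/\pi)^{1/4}\me^{-wx^2/2},\qquad w:=\ka\sinh\theta=\sqrt{\ka\omega+\omega^2/4}.
\end{align}
The first claim in (i) is now the convergence of a Riemann sum. For $\eta\in X_M$ the squares of the coordinates with $k\ne0$ sum to at most $M^2N$. Hence $\psi_\al\ge c^N$ on $X_1$, which has volume at least one. This gives the second claim.

With $r:=\me^{-\ell\theta}$, Mehler's formula reads
\begin{align*}
 \frac{G^\ell_{\al,k}(x,x')}{\la_{\al,k}^\ell\,\psi_{\al,k}(x)\psi_{\al,k}(x')}=\frac1{\sqrt{1-r^2}}\exp\Big(-w\,\frac{r^2(x^2+x'^2)-2rxx'}{1-r^2}\Big).
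\end{align*}
The exponent has modulus at most $wr(1-r)^{-1}(x^2+x'^2)\le C\ell^{-1}(x^2+x'^2)$. Also $-\ln(1-r^2)\le C(\ell|k|)^{-1/2}$ and $\sum_{k\ne0}|k|^{-1/2}\le CN$. Summing over $k$ gives (ii).

Finally, $\|G_{a,k}G_{b,k}\|\le\la_{a,k}\la_{b,k}$. By compactness the norm is attained, so equality would force $\psi_{a,k}=\psi_{b,k}$. By \eqref{eq:ground} this is impossible, since $\ka_a\ne\ka_b$. The ratio of the two sides is continuous in $\omega>0$. It is therefore bounded away from one for $\omega\in[2\ka_0,4d\ka_0]$, which covers at least half of the momenta. This proves (iii).
\end{proof}

\subsection{Transversal reflections and local estimates}
Let $R\le L/2$ be a power of two and $Q:=\{0,\dots,R\}^{d-1}$. The cylinder $\{0,\dots,n\}\times\T$ is covered by the $N/R^{d-1}$ \emph{columns} $\{0,\dots,n\}\times(Rj+Q)$. For an event $B$ determined by one column, let $B^\sharp$ be the intersection of its images in all columns under the reflections in the hyperplanes $\{x_i\in R\Z\}$, $i\ge2$. Suppose that a law $\PP$ is invariant and reflection positive under these reflections. The \emph{chessboard estimate} \cite{FILS78,Bi09} states that, for events $B_j$ determined by distinct columns,
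\begin{align}\label{eq:chess}
 \PP\Big(\bigcap_jB_j\Big)\;\le\;\prod_j\PP\big(B_j^\sharp\big)^{R^{d-1}/N}.
\end{align}
This applies to any nearest neighbour gradient measure on a cylinder with free ends, whose transversal edges carry $V_\be$ and whose longitudinal potentials depend only on the position in direction $\ve_1$. Indeed, given the height differences on the fixed set of a reflection, the two halves are independent and their laws are mirror images.

For $n\ge1$ let $v_\pm>0$ be the unit vectors with $\langle v_-,T^nv_+\rangle=\|T^n\|$. Expanding this inner product by \eqref{eq:T} and dividing by $\|T^n\|$ defines a law $\PP_n$ on interfaces over $\{0,\dots,n\}\times\T$. By the Perron--Frobenius theorem, $v_-$ and $v_+$ are the limits of the normalised vectors $(T^nT^{*n})^jv_0$ and $(T^{*n}T^n)^jv_0$ as $j\to\infty$. The adjoint $T^*$ is obtained from $T$ by replacing $U(t)$ with $U(-t)$. Hence $\PP_n$ is a total variation limit of marginals of the measures just described, and it is reflection positive as well.

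If $A$ is an event determined by $k+1$ consecutive layers, let $T^k_A$ be the operator obtained by inserting $\one_A$ in the integral defining $T^k$. Suppose that on $A$ all deviations are at most $R^d$ and all longitudinal edges of the $i$-th step have type $\al_i$. Then Assumption~\ref{ass:family}-(i) gives, for fixed $k$,
\begin{align}\label{eq:upperG}
 T^k_A(\eta,\eta')\;\lesssim\;(G_{\al_1}\cdots G_{\al_k})(\eta,\eta').
\end{align}

The \emph{cell} $(t,j)$ is the set $\{t-1,t,t+1\}\times(Rj+Q)$. It is \emph{good} if all its edges have deviation at most $R^d$ and all its longitudinal edges have the same type. Otherwise it is \emph{bad}. We always take $\be$ so large that $b-a>4R^d$. Since gradients sum to zero around a plaquette, we have:
\begin{equation}\label{eq:plaq}
\begin{gathered}
 \text{if all deviations in }\{t,t+1\}\times(Rj+Q)\text{ are at most }R^d,\\
 \text{then its longitudinal edges have the same type.}
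\end{gathered}
\end{equation}
Thus a bad cell exhibits one of at most $CR^{d-1}$ \emph{elementary events}. These are the events $\{D(e)>R^d\}$ for the edges $e$ of the cell, and two \emph{wall} events, on which all deviations are at most $R^d$ and the two steps have types $(a,b)$ or $(b,a)$, respectively.

\begin{lemma}\label{lem:local}
\begin{enumerate}[(i)]
\item For fixed $M,\ell$ we have $G_\al^\ell(\eta,\eta')\lesssim T^\ell(\eta,\eta')$ on $X_M\times X_M$.
\item $\la\lesssim\rho\le\|T\|\lesssim\la$.
\item Let $R$ be large enough. For $\be$ and $L$ large, every elementary event $B$ satisfies $\|T^2_{B^\sharp}\|\le\me^{-2\tau N}\rho^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The integral defining $G_\al^\ell(\eta,\eta')$ determines a Gaussian law for $\phi(x)-\al x_1$. Up to a constant, its mean is the harmonic extension of the centred versions of $\eta$ and $\eta'$. By the maximum principle every gradient has mean at most $2M$ in modulus. Its variance is at most $1/\min\{\ka_0,\ka_\al\}$. By Assumption~\ref{ass:family}, the expected difference between the true and the quadratic energy of an edge therefore tends to zero as $\be\to\infty$, uniformly in the edge and in $L,h,\eta,\eta'$. There are at most $d(\ell+1)N$ edges, and Jensen's inequality gives (i).

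(ii) If an operator $K$ with non-negative kernel satisfies $Kv\ge tv$ for some $t>0$ and some non-zero $v\ge0$, then its spectral radius is at least $t$. Take $K=T^\ell$ and $v=\chi_1\psi_\al$. By (i) and Lemma~\ref{lem:gauss} we get $c^N\la_\al^\ell\lesssim\rho^\ell$. As $\ell$ is arbitrary, $\la\lesssim\rho$. In particular $\rho\ge c^N$ for large $\be$ and $L$.

Let $B=\{D(e)>R^d\}$ for an edge $e$ of $\{0,1\}\times Q$. On $B^\sharp$ at least $2^{1-d}N/R^{d-1}$ edges have deviation above $R^d$. Use half of the quadratic term in \eqref{eq:coercive} on these edges, and the other half as in \eqref{eq:crude}. This gives
\begin{align}\label{eq:large}
 \|T_{B^\sharp}\|\le C^N\exp(-cR^{d+1}N).
\end{align}
Since $\PP_1(B^\sharp)\le\|T_{B^\sharp}\|/\|T\|$, it follows from \eqref{eq:chess} that for large $R$, with $\PP_1$-probability at least $1/2$, all deviations in $\{0,1\}\times Q$ are at most $R^d$. By \eqref{eq:plaq} there is $\al$ such that the event $A$ that, in addition, all types equal $\al$ has probability at least $1/4$. By \eqref{eq:chess} and \eqref{eq:upperG},
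\begin{align*}
 4^{-N/R^{d-1}}\;\le\;\PP_1(A^\sharp)\;\lesssim\;\la_\al/\|T\|.
\end{align*}
As $R$ is arbitrary, $\|T\|\lesssim\la$.

(iii) For the events $\{D(e)>R^d\}$ combine \eqref{eq:large} with $\|T\|\le C^N$ and $\rho\ge c^N$. For a wall event, \eqref{eq:upperG}, Lemma~\ref{lem:gauss}-(iii) and part (ii) give $\|T^2_{B^\sharp}\|\lesssim\me^{-3\tau N}\rho^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:power}}
Fix a large power of two $R$ and set
\begin{align*}
 M:=2dR^{d+1},\qquad\ell:=R^{2d+4}.
\end{align*}
It suffices to show that, for $\be$ and $L$ large,
\begin{align}\label{eq:goal}
 \|T^n\|\le\me^{CN/R}\rho^n\qquad\text{for all }n.
\end{align}
For $n\le2\ell$ this follows from Lemma~\ref{lem:local}-(ii). So it is enough to consider those $n>2\ell$ at which $\rho^{-n}\|T^n\|$ sets a record, that is,
\begin{align}\label{eq:record}
 \|T^{n-k}\|\le\rho^{-k}\,\|T^n\|,\qquad0\le k\le n.
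\end{align}

\emph{Step 1. The ends are ordered.} Let $B$ be an elementary event of a cell $(t,0)$ with $1\le t<\ell$. By \eqref{eq:record} and Lemma~\ref{lem:local},
\begin{align*}
 \PP_n(B^\sharp)\;\le\;\frac{\|T\|^{t-1}\,\|T^2_{B^\sharp}\|\,\|T^{n-t-1}\|}{\|T^n\|}\;\le\;\Big(\frac{\|T\|}\rho\Big)^{\ell}\me^{-2\tau N}\;\le\;\me^{-\tau N}.
\end{align*}
Thus $\PP_n(B)\le\exp(-\tau R^{d-1})$ by \eqref{eq:chess}. The same holds for $n-\ell<t<n$. For $R$ large we have $C\ell R^{d-1}\exp(-\tau R^{d-1})\le1/2$, so all these cells are good with probability at least $1/2$. Consecutive good cells share longitudinal edges. Hence there are $\al,\al'\in\{a,b\}$ such that the following event $A_0$ has probability at least $1/8$: in $\{0,\dots,\ell\}\times Q$ and in $\{n-\ell,\dots,n\}\times Q$ all deviations are at most $R^d$, and all types equal $\al$ in the first box and $\al'$ in the second.

\emph{Step 2. Flattening.} For $t\in\{0,\ell,n-\ell,n\}$ let $Y_t$ be uniform on $\R/2M\Z$, independent of each other and of $\phi$. Put
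\begin{align*}
 \zeta_t(y):=\phi(t,y)-\phi(t,0)+Y_t\pmod{2M},\qquad y\in\T.
\end{align*}
The joint law of $(\phi,\zeta)$ is unchanged if the base point $0\in\T$ is replaced by any other point. Choose the base point in the fixed set of a given reflection and condition on the $Y_t$. This shows that the joint law is invariant and reflection positive, so \eqref{eq:chess} applies to it.

Let $A$ be the event that $A_0$ occurs and $\zeta_t(y)\in[0,M]$ for these four $t$ and all $y\in Q$. On $A_0$ the oscillation of $\phi(t,\cdot)$ over $Q$ is at most $dR\cdot R^d=M/2$. Hence $\PP_n(A)\ge\frac18\cdot4^{-4}$, and \eqref{eq:chess} yields
\begin{align}\label{eq:flatcost}
 \PP_n(A^\sharp)\ge2^{-11N/R^{d-1}}\ge\me^{-CN/R}.
\end{align}
On $A^\sharp$ the heights of each of the four layers lie in a translate of $[0,M]+2M\Z$, and neighbouring heights differ by at most $R^d<M$. So they lie in a single one of these intervals. That is, the four layers belong to $X_M$.

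Write $\hat\psi_\al:=\chi_M\psi_\al$ and
\begin{align*}
 J\;:=\;\langle\hat\psi_\al,T^{n-2\ell}\hat\psi_{\al'}\rangle\;=\;\langle\hat\psi_{\al'},T^{n-2\ell}\hat\psi_\al\rangle.
\end{align*}
The equality holds by \eqref{eq:sym}, because $\hat\psi_\al$ and $\hat\psi_{\al'}$ are even. By \eqref{eq:upperG},
\begin{align*}
 \|T^n\|\,\PP_n(A^\sharp)\;\lesssim\;\big\langle v_-,\,(\chi_MG_\al^\ell\chi_M)\,T^{n-2\ell}\,(\chi_MG_{\al'}^\ell\chi_M)\,v_+\big\rangle.
\end{align*}
Our choice of parameters gives $M^2/\ell+\ell^{-1/2}\le C/R$. Apply Lemma~\ref{lem:gauss}-(ii) to both Gaussian factors, and use \eqref{eq:flatcost} and $\|\hat\psi_\al\|,\|\hat\psi_{\al'}\|\le1$. We obtain
\begin{align}\label{eq:up}
 \|T^n\|\;\le\;\me^{CN/R}\,(\la_\al\la_{\al'})^\ell\,J.
\end{align}

\emph{Step 3. Gluing.} By Lemma~\ref{lem:local}-(i) and Lemma~\ref{lem:gauss}-(ii),
\begin{align*}
 T^\ell(\eta,\eta')\ge\me^{-CN/R}\la_\al^\ell\,\hat\psi_\al(\eta)\hat\psi_\al(\eta')\qquad\text{for all }\eta,\eta'\in X,
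\end{align*}
and likewise for $\al'$. Writing $T^{n-\ell}=T^\ell T^{n-2\ell}$, we get
\begin{align*}
 T^{n-\ell}\hat\psi_\al\ge\me^{-CN/R}\la_{\al'}^\ell J\,\hat\psi_{\al'},\qquad
 T^{n-\ell}\hat\psi_{\al'}\ge\me^{-CN/R}\la_\al^\ell J\,\hat\psi_\al.
\end{align*}
Composing the two inequalities bounds the spectral radius of $T^{2(n-\ell)}$ from below:
\begin{align*}
 \rho^{2(n-\ell)}\ge\me^{-CN/R}(\la_\al\la_{\al'})^\ell J^2.
\end{align*}
With \eqref{eq:up} this gives $\|T^n\|\le\me^{CN/R}\la^\ell\rho^{n-\ell}$. Since $\la^\ell\lesssim\rho^\ell$ by Lemma~\ref{lem:local}-(ii), we arrive at \eqref{eq:goal}. \qed

\section{Phase separation}\label{sec:sep}

\subsection{Proof of Theorem~\ref{thm:order}}
Write $Z:=Z_{\cC_L}=\langle v_0,T^Lv_0\rangle$ and $\gamma:=\gamma_{\cC_L}$.

\emph{Step 1. The pressure.} By \eqref{eq:crude} we have $\rho^{L+1}\le\|T^{L+1}\|\le C^N\langle v_0,T^{L-1}v_0\rangle$. Removing the $(d-1)N$ edges that wrap around $\T$, we bound this by $C^NZ_{\La_L}$. On the other hand, Lemma~\ref{lem:fold} and \eqref{eq:F} give $\ln Z\ge P_\be(h)L^d-o(L^d)$, while $Z\le C^N\|T\|^L$. Hence, for fixed $\be$ and $h$,
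\begin{align}\label{eq:pressure}
 \limsup_{L\to\infty}\frac{\ln\rho}N\;\le\;P_\be(h)\;\le\;\liminf_{L\to\infty}\frac{\ln\|T\|}N.
\end{align}
Part (i) now follows from Lemma~\ref{lem:local}-(ii) and Lemma~\ref{lem:gauss}-(i), uniformly in $|h|\le h_0$.

\emph{Step 2. Bad cells on the cylinder.} Fix a large $R$. Let $\be$ and $L$ be so large that Lemma~\ref{lem:local}-(iii) applies and, by Theorem~\ref{thm:power}, $\|T^n\|\le\me^{\tau N}\rho^n$ for all $n$. Consider $k\ge0$ distinct cells $(t,j)$ of one column of $\cC_L$, all with $t$ of the same parity. Let $B$ be the intersection of elementary events $B_1,\dots,B_k$ of these cells, listed in increasing order of $t$. For suitable $n_i\ge0$ with $\sum_in_i=L-2k$,
\begin{align*}
 Z\,\gamma(B^\sharp)=\big\langle v_0,\,T^{n_0}T^2_{B_1^\sharp}T^{n_1}\cdots T^2_{B_k^\sharp}T^{n_k}v_0\big\rangle\;\le\;C^N\rho^L\,\me^{-\tau Nk}.
\end{align*}
Insert this in \eqref{eq:chess}, taking the product over all columns, so that the exponents add up to one. Every set $\Gamma$ of cells has a subset of at least half its size on which $t$ has constant parity. A union bound over the elementary events of this subset gives
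\begin{align}\label{eq:cyl}
 Z\,\gamma(\text{all cells of }\Gamma\text{ are bad})\le C^N\rho^Lq^{|\Gamma|},\qquad q:=\big(CR^{d-1}\me^{-\tau R^{d-1}}\big)^{1/2}.
\end{align}
Note that $q\to0$ as $R\to\infty$.

\emph{Step 3. Bad cells under a minimiser.} Keep $\be$ and $h$ fixed, let $\mu$ be a minimiser, and let $\Gamma$ be a finite set of cells of $\Z^d$. Choose a sublattice of $R\Z^d$ of finite index whose translates of $\Gamma$ are disjoint. Let $\Gamma_1,\dots,\Gamma_k$ be those translates that lie in the box $K_L$ of Lemma~\ref{lem:fold}. Then $k/L^d$ has a positive limit as $L\to\infty$. Let $E_i$ be the event that all cells of $\Gamma_i$ are bad, and $\Phi:=\prod_i(1+\one_{E_i})$. Expanding the product and using \eqref{eq:cyl} and \eqref{eq:pressure}, we find
\begin{align*}
 \ln\big(Z\,\gamma[\Phi]\big)\;\le\;P_\be(h)L^d+k\ln\big(1+q^{|\Gamma|}\big)+o(L^d).
\end{align*}
With $\nu_L$ from Lemma~\ref{lem:fold}, the entropy inequality gives
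\begin{align*}
 \ln\big(Z\,\gamma[\Phi]\big)\;\ge\;\nu_L[\ln\Phi]-F_{\nu_L}(\cC_L)\;\ge\;k\,\mu(E_1)\ln2+P_\be(h)L^d-o(L^d).
\end{align*}
Letting $L\to\infty$, we conclude that
\begin{align}\label{eq:peierls}
 \mu(\text{all cells of }\Gamma\text{ are bad})\le2q^{|\Gamma|}.
\end{align}

\emph{Step 4. Conclusion.} Identify the cells with the points $(t,j)$ of $\Z^d$. For small $q$, \eqref{eq:peierls} and the usual Peierls argument show that almost surely the good cells have a unique infinite nearest neighbour cluster, and that a given cell belongs to it with probability at least $1-Cq$. Neighbouring cells share a longitudinal edge. So all longitudinal edges in this cluster have the same type, which we call $\al_\infty$.

By \eqref{eq:F} and \eqref{eq:coercive},
\begin{align*}
 F_\mu(\La_n)\;\ge\;\tfrac12\,\mu[H_{\La_n}]-\ln\int\me^{-H_{\La_n}/2}\;\ge\;c\sum_{e\subset\La_n}\mu[D(e)^2]-Cn^d.
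\end{align*}
As $n^{-d}F_\mu(\La_n)\to-P_\be(h)\le C$, we get $\mu[D(e)^2]\le C$. Consequently, for longitudinal $e$,
\begin{align*}
 \mu\big[|\nabla\phi(e)-\al_\infty|\big]\le C+Cq\,(b-a).
\end{align*}
Since $b-a\to\infty$, part (ii) follows by choosing first $R$ and then $\be$ large. \qed

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:BK}}

\emph{Step 1. Reduction to Assumption~\ref{ass:family}.} Properties (i)--(iii) are invariant under a rescaling of the heights. In Theorem~\ref{thm:main} we may assume that $V(0)=0$. Let $g$ be the affine function from Assumption~\ref{ass:V}. By that assumption and \eqref{eq:growth},
\begin{align*}
 V(t)\ge ct^2,\qquad(V-g)(t)\ge c\dist(t,\{a,b\})^2.
\end{align*}
Moreover, $V(t)$, $(V-g)(a+t)$ and $(V-g)(b+t)$ are at most $C(t^2+|t|^m)$. Hence Assumption~\ref{ass:family} holds with
\begin{align*}
 V_\be(t)=\be V(t/\sqrt\be),\quad U_\be(t)=\be\,(V-g)(t/\sqrt\be),\quad a_\be=\sqrt\be\,a,\quad b_\be=\sqrt\be\,b,
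\end{align*}
and $(\ka_0,\ka_a,\ka_b)=(V''(0),V''(a),V''(b))$.

In Theorem~\ref{thm:BK} put $\be:=\ln(p/(1-p))$, $V_\be:=V$ and $s_\be:=s$. The definition of $s$ says that $p\,\me^{s^2/(2\ka)}=(1-p)\,\me^{s^2/(2\ka')}$. Completing squares, we find for a suitable $r_\be$ that
\begin{align*}
 U_\be(t)=-\ln\big(\me^{-\ka(t-a)^2/2}+\me^{-\ka'(t-b)^2/2}\big).
\end{align*}
Assumption~\ref{ass:family} then holds with $(\ka_0,\ka_a,\ka_b)=(\ka,\ka,\ka')$. It remains to prove (i)--(iii) for $V_\be$ under Assumption~\ref{ass:family}.

\emph{Step 2. The relevant stresses.} Put $\si_1(u):=\si(u\ve_1)$, and let $\si_1^*$ be its Legendre transform. As $\si$ is convex and even in each coordinate, $\si(v)\ge\si_1(v_1)$ for all $v\in\R^d$. Hence $P(s\ve_1)=\si_1^*(s)$ by Lemma~\ref{lem:vp}, and $s\ve_1$ is a subgradient of $\si$ at $u\ve_1$ whenever $s\in\partial\si_1(u)$. Writing $s=s_\be+h/(b-a)$, we have for all $h\in\R$
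\begin{align*}
 P_\be(h)=\si_1^*(s)+r_\be-\frac{ha}{b-a}.
\end{align*}
Let $u\in I$ and $s\in\partial\si_1(u)$. Then $(u-a)/(b-a)\in[\de,1-\de]$ is a subgradient of the convex function $P_\be$ at $h$. Let $h_*:=p_a-p_b$ and $h_0:=|h_*|+1$. By Theorem~\ref{thm:order}-(i), the increments of $P_\be$ over $[h_*-1,h_*]$ and $[h_*,h_*+1]$ tend to $0$ and $1$, respectively. So $|h|\le h_0$ for large $\be$, uniformly in $u$ and $s$.

Apply Theorem~\ref{thm:order}-(ii) with $\de/2$ in place of $\de$, and average over $n$ consecutive edges. Since $\dist(u,\{a,b\})\ge\de(b-a)$, we obtain the following for all large $\be$. If $u\in I$, $s\in\partial\si_1(u)$ and $\mu$ minimises $f_{s\ve_1}$, then
\begin{align}\label{eq:gap}
 \mu\bigg[\Big|\frac{\phi(n\ve_1)-\phi(0)}n-u\Big|\bigg]\;\ge\;\frac\de2\,(b-a)\qquad\text{for all }n\ge1.
\end{align}

\emph{Step 3. Conclusion.} Suppose that $\mu$ is a tempered ergodic gradient Gibbs measure with tilt $u\ve_1$, $u\in I$, and let $s\in\partial\si_1(u)$. By Lemma~\ref{lem:vp}-(ii), $f_{s\ve_1}(\mu)=\si_1(u)-su=-P(s\ve_1)$, so $\mu$ is a minimiser. Then \eqref{eq:gap} contradicts \eqref{eq:sublin}. This proves (i).

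Suppose that $\si_1$ is not affine on $I$. Then its subgradients at interior points of $I$ fill a non-degenerate interval. Choose $s$ in this interval at which $\si_1^*$ is differentiable. The function $t\mapsto\si_1(t)-st$ has a unique minimiser $u$, and $u\in I$. By Lemma~\ref{lem:sfe} there is a tempered ergodic minimiser $\mu$ of $f_{s\ve_1}$. By Lemma~\ref{lem:vp}-(ii) its tilt $v$ satisfies
\begin{align*}
 \si_1(v_1)-sv_1\;\le\;\si(v)-sv_1\;\le\;f_{s\ve_1}(\mu)\;=\;-\si_1^*(s).
\end{align*}
Hence $v_1=u$, and again \eqref{eq:gap} contradicts \eqref{eq:sublin}. This proves (ii).

Finally, let $u\in I$. Under $\mu_{L,u\ve_1}$ the variable $\phi(n\ve_1)-\phi(0)$ has mean $nu$, by translation invariance. By Lemma~\ref{lem:vp}-(iii) these measures are tight, and every limit point satisfies \eqref{eq:gap}. Fatou's lemma and the Cauchy--Schwarz inequality give (iii). \qed

\end{document}
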